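\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsection]{Definition}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Olog}{\Omega^{\log}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

\title{Factoring overconvergent $F$-isocrystals\\
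with maximal gaps between their slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generic slopes of an overconvergent $F$-isocrystal with simple
monodromy group attach a rational number to each node of the Dynkin
diagram. By a theorem of Drinfeld and Kedlaya, these `gaps' are at
most $1$. We study the consequences of equality for isocrystals on a
smooth variety of any dimension over a finite field.

If two adjacent gaps equal $1$, then the isocrystal is pulled back
from a curve, up to a generically finite cover. Its $\ell$-adic
companions are then of geometric origin. For an isocrystal of rank
$n$ with coefficients in $\Qp$ and integral generic slopes, either the
slope grading is trivial or minuscule, or the isocrystal comes from a
variety of dimension at most $n-2$. The proofs rest on a theorem of
Ax--Schanuel type for Kummer classes in characteristic $p$.
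\medskip\par\noindent
\emph{2020 Mathematics Subject Classification} 14F30, 14G15, 14F35
\end{abstract}

\section*{Introduction}
It is conjectured that an irreducible lisse $\ell$-adic sheaf $\cL$ on
a smooth variety $X$ over a finite field, with determinant of finite
order, always arises from the cohomology of a family of varieties,
cf.~\cite[\S1]{Dr}. We say that $\cL$ is \emph{of geometric origin}
if, on a dense open subset and after extending the base field to its
algebraic closure, it is a subquotient of
$R^i\pi_!\overline{\mathbf Q}_\ell$ for a morphism $\pi$ of finite
type. For curves the conjecture is a theorem of
L.~Lafforgue~\cite{LL}. In higher dimension it is open, with results
in rank $2$ due to Krishnamoorthy and P\'al~\cite{KP}.

Over the complex numbers, questions of this kind are approached
through factorization theorems. Corlette and Simpson~\cite{CS} show
that Zariski dense local systems of rank $2$, quasi-unipotent at
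infinity, come from curves or from Shimura varieties. In rank $3$,
Langer and Simpson~\cite{LS} use that a Zariski dense variation of
Hodge structure of type $(1,1,1)$ comes from a curve, see
also~\cite{MW}. For integral variations of level at least $3$ with
large monodromy, Khelifa~\cite{Kh} bounds the dimension of the period
image linearly in the Hodge numbers. Our aim is to obtain
factorization theorems over finite fields, where there is neither a
Hodge filtration nor a complex period map.

The part of the Hodge numbers will be played by the multiplicities of
the generic slopes $s_1\leq\cdots\leq s_n$ of an absolutely
irreducible overconvergent $F$-isocrystal $\cE$. Drinfeld and
Kedlaya~\cite{DK} proved that $s_{i+1}-s_i\leq1$, refining estimates
of V.~Lafforgue~\cite{VL}. These inequalities are the same in every
dimension. We show that when they are equalities at two consecutive
steps, the number of variables on which $\cE$ really depends is
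bounded.

The results are in section~\ref{sec-factor}. Suppose first that the
connected geometric monodromy group of $\cE$ is $\SL_n$. By
corollary~\ref{cor-curve}, if
\[
s_{i+1}-s_i=s_i-s_{i-1}=1
\]
for some $i$, then $\cE$ becomes a pull-back from a curve on a
generically finite cover of an open subset of $X$. The conjecture
above therefore holds for its $\ell$-adic companions. The same is
true for any almost simple monodromy group as soon as the bound of
Drinfeld and Kedlaya is attained at two adjacent nodes of the Dynkin
diagram. There is no condition on $p$, on the field of coefficients
or on the ramification, and $X$ need not lift to characteristic $0$.

Corollary~\ref{cor-extremal} deduces what happens in the extremal
case, with no hypothesis on the monodromy group. If two slopes at a
single closed point differ by $n-1$, then either $\cE$ comes from a
curve or its connected monodromy group is the image of $\SL_2$ in a
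symmetric power.

When the middle slope has higher multiplicity, the curve has to be
replaced by a variety of bounded dimension, see
theorem~\ref{thm-main}. Assume for example that $\cE$ has
coefficients in $\Qp$, integral generic slopes and connected monodromy
group $\SL_n$. According to corollary~\ref{cor-ordinary}, it comes
from a variety whose dimension is at most the multiplicity of any
slope other than the first and the last. If $\cE$ does not come from
dimension $n-2$, the bound $s_n-s_1\leq n-1$ thus improves to
$s_n-s_1\leq1$. To our knowledge these statements are new, already for
$n=3$.

A gap equal to $1$ gives rise to Kummer classes, which are the
canonical coordinates of~\cite{De}. In section~\ref{sec-kummer} we
prove that the differential relations between such classes are
explained by an algebraic fibration. The idea that the coefficients of
a relation between logarithmic forms are first integrals comes from
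Ax~\cite{Ax}; other analogues of his theorem in characteristic $p$ are
found in~\cite{Ko}. The difficulty here is inseparability, which is
removed by choosing a purely inseparable extension where a certain
rank is maximal. Section~\ref{sec-isotropic} derives a statement in
the style of Castelnuovo and de Franchis, and section~\ref{sec-isoc}
shows that the integrability of the connection supplies its
hypothesis. Overconvergence enters through companions and through the
parabolicity theorem of D'Addezio~\cite{DA2}.

The conjecture on geometric origin is not proved in general. Our
method uses gaps exactly equal to $1$. In particular, we do not know
whether the inequality $s_n-s_1>1$ alone forces an isocrystal with
monodromy group $\SL_n$ to come from dimension $n-2$ when the slopes
are fractional.

\section{Preliminaries}
\subsection{Basic notations.}
We fix a prime number $p$, an algebraic closure $k$ of $\Fp$ and a
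prime $\ell\neq p$. A \emph{variety} is a smooth, separated and
geometrically connected scheme of finite type over a finite subfield
of $k$. This subfield may be enlarged at any time. The letter $L$
denotes a finite extension of $\Qp$, and tensor products with $L$ or
$O_L$ are taken over $\Zp$.

\subsection{$F$-isocrystals and their companions.}\label{prel-isoc}
We refer to~\cite{Ke} for the general theory. An $F$-isocrystal
\emph{with coefficients in $L$} is an $F$-isocrystal for the absolute
Frobenius, endowed with an action of $L$. Its slopes are those of the
underlying $F$-isocrystal, and ranks and multiplicities are divided by
$[L:\Qp]$. Embed $L$ in an algebraic closure of $W(k)[1/p]$. The
\emph{geometric monodromy group} $G$ of an overconvergent
$F$-isocrystal $\cE$ on a variety $X$ is the tannakian group of the
underlying isocrystal on $X_k$, after extension of scalars from
$L\otimes W(k)$ to this algebraic closure.

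Let $\cE$ be absolutely irreducible. After enlarging $L$ and twisting
by a constant object of rank one, its determinant has finite order.
The following facts are then available, see~\cite{Abe}, \cite{AE}
and~\cite{DA1}.
\begin{itemize}
\item[(a)] There is an $\ell$-adic \emph{companion} $\cL$, a lisse
sheaf with the same characteristic polynomials of Frobenius. For every
morphism of varieties $Z\to X$, the geometric monodromy groups of the
pull-backs of $\cE$ and $\cL$ have isomorphic neutral components.
\item[(b)] The group $G^0$ is semisimple. It is also the neutral
component of the arithmetic monodromy group, and the latter becomes
connected on a finite \'etale cover.
\item[(c)] An overconvergent $F$-isocrystal with the same
characteristic polynomials as $\cE$ is isomorphic to $\cE$.
\end{itemize}

We say that $\cE$ is \emph{of simple type} if $G^0$ is almost simple
and acts irreducibly, with no condition on the determinant. By (b),
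the Lie algebra of $G$ is then the part of trace zero of the Lie
algebra of the arithmetic monodromy group. It defines a subobject
$\fg\subset\End(\cE)$, with coefficients in $L$, which is stable under
the bracket and unchanged by twisting.

\begin{dfn}
The $F$-isocrystal $\cE$ \emph{comes from dimension $d$} if there are
varieties $X'$ and $Y$ with $\dim Y\leq d$, a dominant and generically
finite morphism $X'\to X$ and a dominant morphism $f\colon X'\to Y$,
such that $\cE_{|X'}$ is the pull-back by $f$ of an overconvergent
$F$-isocrystal on $Y$.
\end{dfn}

\subsection{Slopes and gaps.}\label{prel-slopes}
Let $U\subset X$ be a dense open subset on which the slopes of $\cE$
are constant. As convergent $F$-isocrystals on $U$, both $\cE$ and
$\fg$ have an increasing slope filtration $S_a$, with $\gr_a$ isoclinic
of slope $a$. This filtration is exact, is compatible with tensor
products and splits canonically at a perfect point. A fibre of $\fg$
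is thus a $\mathbf Q$-graded semisimple Lie algebra. Over an
algebraically closed field, choose a Cartan subalgebra in degree $0$
and simple roots of non-negative degree. The degrees of the simple
roots will be called the \emph{gaps} of $\cE$. For $G^0=\SL_n$ they are
the numbers $s_{i+1}-s_i$. We need three more facts.
\begin{itemize}
\item[(d)] Consecutive generic slopes of an indecomposable
overconvergent $F$-isocrystal differ by at most $1$, see
\cite[\S1.1]{DK}. It follows that all gaps are at most $1$. Indeed,
after making the monodromy group connected, the gap at a simple root
is the difference between the two largest slopes in an irreducible
representation whose highest weight is a positive multiple of the
corresponding fundamental weight.
\item[(e)] Restriction of convergent $F$-isocrystals from $U_k$ to its
generic point is fully faithful, see \cite[\S2]{DK}, where this is
derived from~\cite{dJ}.
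\item[(f)] For an overconvergent $F$-isocrystal with constant slopes,
the monodromy group of the underlying convergent isocrystal is the
stabilizer of the slope filtration in the geometric monodromy group
\cite[Theorem~1.1.1]{DA2}.
\end{itemize}
If $\cE$ is of simple type, then (f), applied to $\fg$ and projected to
the chosen embedding of $L$, shows that the convergent monodromy group
of $\fg$ contains the parabolic subgroup of the adjoint group with Lie
algebra $S_0$.

For an integer $a$, the isoclinic object $\gr_a\fg$ corresponds to an
$L$-linear representation $V_a$ of $\pi_1(U_k)$, in a way compatible
with pull-back, see~\cite{Cr}.

\subsection{Logarithmic forms.}\label{prel-log}
Let $K$ be a field of characteristic $p$ with a finite $p$-basis
$y=(y_i)$. Every element of $K$ is uniquely of the form
$\sum x_\alpha^py^\alpha$, with $0\leq\alpha_i<p$. Let $\psi$ send this
element to $x_0$, and let it act on $\Omega^j_K$ through the
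coefficients in the basis of the products of the $\dlog y_i$. On closed
forms, $\psi$ is the Cartier operator. It fixes the products of
logarithmic forms. By Cartier's theorem, a closed $1$-form fixed by
$\psi$ belongs to
\[
\Olog_K=\dlog K^\times\cong K^\times/K^{\times p},
\]
see~\cite[\S9.2]{GS}. For any algebraically closed subfield $F$ of $K$,
\begin{equation}\label{eq-indep}
F\otimes_{\Fp}\Olog_K\longrightarrow\Omega^1_K\quad\text{is injective.}
\end{equation}
To see this, take a shortest $F$-linear relation between
$\Fp$-independent logarithmic forms, with one coefficient equal to $1$.
Applying $\psi$ replaces the coefficients by their $p$th roots, so they
all lie in $\Fp$, which is absurd.

\subsection{Kummer classes.}\label{prel-kummer}
A \emph{Kummer class} of $K$ is an element of
$\cK(K)=\varprojlim K^\times/K^{\times p^m}$. This is a complete,
separated and torsion free $\Zp$-module with
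$\cK(K)/p^m=K^\times/K^{\times p^m}$. It is written multiplicatively,
except after extension of scalars. For $q\in\cK(K)$, we let
$q^{(m)}\in K^\times$ be a representative of $q$ modulo $p^m$th powers,
and $\dlog q=\dlog q^{(m)}$ for any $m\geq1$. A finite purely
inseparable extension of $K$ does not change $\Qp\otimes\cK(K)$.

Let $\cO$ be a Cohen ring of $K$ and $\Omega^\bullet_\cO$ its
$p$-adically completed de Rham complex. Put
\[
\rH^*(K)=\varprojlim_m\rH^*(\Omega^\bullet_\cO/p^m).
\]
Since $\dlog(1+px)=d\log(1+px)$, the logarithmic differential of a lift
defines a $\Zp$-linear map $c\colon\cK(K)\to\rH^1(K)$. Any morphism of
fields with finite $p$-bases lifts to their Cohen rings, and the
resulting map of rings $\rH^*$ is compatible with $c$.

\begin{lemma}\label{lem-torsion}
If a $\Zp$-linear combination of products $c(q_1)\cdots c(q_j)$ is a
torsion element of $\rH^j(K)$, then the same combination of the forms
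$\dlog q_1\wedge\cdots\wedge\dlog q_j$ vanishes in $\Omega^j_K$.

In particular, if $\dlog u_1,\ldots,\dlog u_d$ are linearly
independent over $K$, then the $2^d$ products of distinct $c(u_i)$ are
linearly independent in $\Qp\otimes\rH^*(K)$. The map $c$ is injective
after tensoring with $\Qp$.
\end{lemma}
\begin{proof}
Lift the $p$-basis $y$ to $\cO$ and let $\varphi$ be the Frobenius lift
with $\varphi(y_i)=y_i^p$. Then $\cO=\bigoplus\varphi(\cO)y^\alpha$, and
$\sum\varphi(x_\alpha)y^\alpha\mapsto x_0$ is a $\Zp$-linear lift of
$\psi$, which we extend to forms as before. For
$\theta_i=y_i\partial/\partial y_i$ one has
$\psi\theta_i=p\theta_i\psi$, so $\psi d=pd\psi$.

Suppose that $p^n$ kills the class, and represent the class modulo
$p^{n+1}$ by a combination $\eta$ of products of logarithmic forms.
Then $p^n\eta\equiv d\beta\pmod{p^{n+1}}$. Applying $\psi^{n+1}$ gives
$\psi^{n+1}\eta\equiv0\pmod p$. As $\psi\eta\equiv\eta\pmod p$, the
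first statement follows. For the second one, scale a relation so that
one coefficient is a unit. For the last one, note that a non-trivial
Kummer class is of the form $u^{p^n}$ with $\dlog u\neq0$.
\end{proof}

The next lemma is a form of the classical construction of canonical
coordinates.

\begin{lemma}\label{lem-dwork}
Let $\varphi$ be any Frobenius lift on $\cO$, and let
$\eta\in\Omega^1_\cO[1/p]$ be a closed form such that
$\varphi\eta-p\eta$ is exact. The class of $\eta$ in
$\Qp\otimes\rH^1(K)$ is $c(q)$ for a unique $q\in\Qp\otimes\cK(K)$. If
$q$ is trivial, then $\eta$ is exact.
\end{lemma}
\begin{proof}
Put $\varphi_1=\varphi/p$ on $1$-forms. After scaling, we can assume
that $\eta$ is integral and that $(\varphi_1-1)\eta=dg$ with $g\in\cO$.
Since $\varphi_1$ lifts the inverse Cartier operator, we have
$\eta=\dlog u+p\eta'$ for some $u\in\cO^\times$. We take $u=1$ if $p$
divides $\eta$.

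Let $g_1=p^{-1}\log(\varphi(u)/u^p)\in\cO$. Then
$d(g-g_1)=p(\varphi_1-1)\eta'$, so $g-g_1=\varphi(z)+pg'$ with
$z,g'\in\cO$. The closed form $\eta_1=\eta'-dz$ satisfies
$(\varphi_1-1)\eta_1=d(g'+z)$, and $\eta=\dlog u+p\,dz+p\eta_1$. By
iteration,
\[
\eta=\sum_{m\geq0}p^m\dlog u_m+d\Bigl(\sum_{m\geq0}p^{m+1}z_m\Bigr).
\]
Take $q=\prod\bar u_m^{\,p^m}$. If some $u_m$ differs from $1$, the
first one that does is not a $p$th power modulo $p$, so $q$ is
non-trivial. Uniqueness follows from lemma~\ref{lem-torsion}.
\end{proof}

\section{First integrals of Kummer classes}\label{sec-kummer}
\subsection{The rank of a system of Kummer classes.}
In this section and the next, $K$ is a separable closure of a finitely
generated extension of $k$. Its finite purely inseparable extensions
are of the same kind.

Let $q=(q_1,\ldots,q_N)$ be a system of Kummer classes of $K$. A
\emph{root} of $(K,q)$ is a pair $(K',q')$, where $K'/K$ is finite and
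purely inseparable and where $q'_i\in\cK(K')$ satisfies
$(q'_i)^{p^m}=q_i$, for some $m\geq0$ independent of $i$. A root of a
root is a root. The \emph{rank} of $q$ is the maximum, over all roots,
of the dimension of the $K'$-span of the $\dlog q'_i$.

\begin{thm}\label{thm-ax}
Let $d$ be the rank of $q$. There are a finite purely inseparable
extension $K'/K$, a field $k\subset C\subset K'$, elements
$t_1,\ldots,t_e\in C$ with $e\leq d$, and classes
$u_1,\ldots,u_{d-e}\in\cK(K')$ with the following properties.
\begin{enumerate}
\item The forms $\dlog t_i$ and $\dlog u_j$ are linearly independent
over $K'$.
\item The $t_i$ form a $p$-basis of $C$, and $C$ is algebraic over
$k(t_1,\ldots,t_e)$.
\item Each $q_i$ belongs to the $\Zp$-submodule of $\cK(K')$ generated
by the $u_j$ and the image of $\cK(C)$.
\end{enumerate}
\end{thm}
\begin{proof}
Replace $(K,q)$ by a root for which the maximum is attained. We will
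take $K'=K$. The fields
\[
K_m=K^{p^m}\bigl(q_1^{(m)},\ldots,q_N^{(m)}\bigr)
\]
do not depend on the representatives and form a decreasing sequence.
Put $C=\bigcap_mK_m$.

We begin by bounding the degree of $K_m$ over $K^{p^m}$. The field
$K_m^{1/p^m}$, with the classes $q_i^{1/p^m}$, is a root of $(K,q)$.
Modulo $p$th powers, these classes are represented by the
$(q_i^{(m+1)})^{1/p^m}$. At most $d$ of them are $p$-independent, and
$K_{m+1}=K_m^p(q_1^{(m+1)},\ldots,q_N^{(m+1)})$. Hence
$[K_{m+1}:K_m^p]\leq p^d$ and, by induction,
$[K_m:K^{p^m}]\leq p^{md}$.

Suppose that $y_1,\ldots,y_d\in K_m$ have independent differentials in
$\Omega^1_K$, with $m\geq1$. The monomials $y^\beta$ with
$0\leq\beta_i<p^m$ are independent over $K^{p^m}$, so they form a basis
of $K_m$. For every $x\in K_m$, it follows that
\begin{align}
dx&=\sum_i a_i\,dy_i&&\text{with }a_i\in K_m,\label{eq-diff}\\
x&=\sum_{0\leq\alpha_i<p}x_\alpha^p\,y^\alpha&&\text{with }
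x_\alpha\in K_{m-1}.\label{eq-digits}
\end{align}
Both expansions are unique, even if coefficients in $K$ are allowed.
In particular $K_m\cap K^p=K_{m-1}^p$.

Let $t=(t_1,\ldots,t_e)$ be a maximal family in $C$ with independent
differentials in $\Omega^1_K$. The span of $dK_1$ is the span of the
$\dlog q_i$ and has dimension $d$. We can therefore choose
$u_1,\ldots,u_{d-e}$ among the $q_i$ so that the first property holds.
The formulas above apply with $y=(t,u^{(m)})$, for every $m\geq1$.

If $x\in C$, then $x\in K^p(t)$ by maximality, say
$x=\sum x_\alpha^pt^\alpha$. By~(\ref{eq-digits}), the $x_\alpha$ lie in
all $K_m$. Thus $C=C^p(t)$, so $t$ is a $p$-basis of $C$ and
$C\subset K^{p^m}(t)$ for all $m$. Let $F$ be the algebraic closure of
$k(t)$ in $\bar K$. Every $x\in C$ is a $p^m$th power in $FK$ for all
$m$. The field $FK$ is separable algebraic over a finitely generated
extension of $F$ containing $x$, so $x$ is already a $p^m$th power in
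that extension for all $m$. This forces $x\in F$ and proves the second
property.

Let $\Lambda$ be the group of all $r\in\cK(K)$ with $r^{(m)}\in K_m$ for
every $m$. It contains $C^\times$ and the $q_i$. For $r\in\Lambda$,
formula~(\ref{eq-diff}) gives
\[
\dlog r=\sum_ia_i\dlog t_i+\sum_jb_j\dlog u_j
\qquad\text{with }a_i,b_j\in C.
\]
The $da_i$ and $db_j$ lie in the span of the $dt_i$. As $\dlog r$ is
closed, we get $db_j=0$, so $b_j$ is a $p$th power. As $\dlog r$ is
fixed by $\psi$, we get $b_j=b_j^{1/p}$, so $b_j$ is the class of an
integer $n_j$. The remaining form $\sum a_i\dlog t_i$ is a closed
element of $\Omega^1_C$ fixed by $\psi$. It equals $\dlog x$ for some
$x\in C^\times$, and therefore
\[
r=x\cdot\prod_ju_j^{n_j}\cdot r_1^p\qquad\text{with }r_1\in\cK(K).
\]
Now $(r_1^{(m)})^p\in K_{m+1}\cap K^p=K_m^p$, so $r_1\in\Lambda$.
Repeating the argument and passing to the limit gives the third
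property.
\end{proof}

\section{Isotropic systems of Kummer classes}\label{sec-isotropic}
\subsection{}\label{iso-setup}
Let $b\geq1$ and let $x_1,\ldots,x_b,x'_1,\ldots,x'_b$ be elements of
$L\otimes\cK(K)$ which are linearly independent over $L$. Denote their
span by $I$ and assume that
\begin{equation}\label{eq-iso}
\sum_{i=1}^bc(x_i)c(x'_i)=0\quad\text{in }L\otimes\rH^2(K).
\end{equation}
After multiplication by a power of $p$, these elements lie in
$O_L\otimes\cK(K)$. Let $q$ be the system of all their coordinates with
respect to a $\Zp$-basis of $O_L$.

\begin{lemma}\label{lem-rank}
The rank of $q$ is at most $b[L:\Qp]$.
\end{lemma}
\begin{proof}
Multiplication by the symplectic tensor $\sum x_i\wedge x'_i$ maps
$\bigwedge^{b-1}I$ onto $\bigwedge^{b+1}I$. By~(\ref{eq-iso}), any
product of $b+1$ elements of $c(I)$ vanishes. Over $\overline{\mathbf
Q}_p$, the span of $q$ is the sum of the $[L:\Qp]$ conjugates of $I$.
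Any product of more than $b[L:\Qp]$ of the classes $c(q_i)$ is
therefore torsion. This persists for every root of $(K,q)$, and we
conclude by lemma~\ref{lem-torsion}.
\end{proof}

\begin{lemma}\label{lem-rank-one}
If $b=1$, the rank of $q$ is at most $1$.
\end{lemma}
\begin{proof}
The hypotheses of~\ref{iso-setup} are preserved by finite purely
inseparable extensions. It is thus enough to find $t\in K$ such that
the coordinates of all elements of $I^\circ=I\cap(O_L\otimes\cK(K))$
have their logarithmic differentials in $K\,dt$.

As $\cK(K)$ is separated, $I^\circ$ is a lattice in $I$. Write
$R=O_L/p=k_L[\varpi]/(\varpi^\epsilon)$, where $k_L$ is the residue
field, and let $\eta,\eta'\in R\otimes\Olog_K$ be the images of a basis
of $I^\circ$. They are linearly independent modulo $\varpi$, because
$I^\circ$ is saturated. By lemma~\ref{lem-torsion},
$\eta\wedge\eta'=0$ in $R\otimes\Omega^2_K$.

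For an embedding $\sigma\colon k_L\to k$, reduction modulo $\varpi$
gives closed forms $\eta_\sigma,\eta'_\sigma\in\Omega^1_K$. They are
independent over $k$ by~(\ref{eq-indep}), so
$\eta'_\sigma=a_\sigma\eta_\sigma$ with $a_\sigma\in K$ not in $k$. The
Cartier operator takes these forms to the ones attached to
$\sigma^{1/p}$. If $da_\sigma=0$, it follows that
$a_{\sigma^{1/p}}=a_\sigma^{1/p}$. This cannot hold for every $\sigma$,
since then $a_\sigma^{\#k_L}=a_\sigma$. Fix $\sigma$ such that
$t=a_\sigma$ has $dt\neq0$. From $d\eta'_\sigma=0$ we obtain
$dt\wedge\eta_\sigma=0$, so $\eta_\sigma$ and $\eta'_\sigma$ lie in
$K\,dt$.

Decompose $\Olog_K=A\oplus A'$ over $\Fp$, with $A=\Olog_K\cap K\,dt$.
Let $F$ be the algebraic closure of $k(t)$. The extension $K/k(t)$ is
separable, so $\Omega^1_K/K\,dt$ embeds in $\Omega^1_{FK}$. Applied to
$FK$, statement~(\ref{eq-indep}) shows that
\begin{equation}\label{eq-fibre}
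F\otimes_{\Fp}A'\longrightarrow\Omega^1_{FK}\quad\text{is injective.}
\end{equation}
Write $\eta=\alpha+\beta$ and $\eta'=\alpha'+\beta'$ with
$\alpha,\alpha'\in R\otimes A$ and $\beta,\beta'\in R\otimes A'$. We
must prove that $\beta=\beta'=0$. By~(\ref{eq-fibre}), both are
divisible by $\varpi$. If they do not both vanish, let $\varpi^j$ be the
largest power dividing both, so $1\leq j<\epsilon$. Dividing by
$\varpi^j$, reducing modulo $\varpi$ and applying $\sigma$ gives
$\gamma,\gamma'\in k\otimes A'$, not both zero. Since
$\alpha\wedge\alpha'=0$ and $2j\geq j+1$, the relation
$\eta\wedge\eta'=0$ yields
\[
\eta_\sigma\wedge(\gamma'-t\gamma)=0.
\]
So $\gamma'-t\gamma\in K\,dt$, and~(\ref{eq-fibre}) gives
$\gamma'=t\gamma$ in $F\otimes A'$. As $t\notin k$, this implies
$\gamma=\gamma'=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop-cdf}
In the situation of~\ref{iso-setup}, let $K'$, $C$ and
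$t_1,\ldots,t_e$ be given by theorem~\ref{thm-ax}. Then
$e\leq b[L:\Qp]$, and $e\leq1$ if $b=1$. Some non-zero element of $I$
lies in the image of $L\otimes\cK(C)$.
\end{prop}
\begin{proof}
The bounds follow from the two lemmas. Put
$\tau=c(t_1)\cdots c(t_e)\in\rH^e(K')$. The de Rham complex of a Cohen
ring of $C$ vanishes in degree $e+1$, so $\tau\,c(r)=0$ for all
$r\in\cK(C)$.

Modulo the image of $L\otimes\cK(C)$, the $x_i$ and $x'_i$ are
congruent to elements $\mu_i$ and $\mu'_i$ of $\bigoplus_jLu_j$.
Multiplying~(\ref{eq-iso}) by $\tau$ gives
$\tau\sum c(\mu_i)c(\mu'_i)=0$. By lemma~\ref{lem-torsion}, this means
that $\sum\mu_i\wedge\mu'_i=0$ in $\bigwedge^2(\bigoplus_jLu_j)$. The
$2b$ elements $\mu_i,\mu'_i$ therefore satisfy a non-trivial linear
relation. The corresponding combination of the $x_i,x'_i$ has the
required property.
\end{proof}

\section{The Kummer classes of an $F$-isocrystal}\label{sec-isoc}
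\subsection{The generic fibre.}\label{generic}
Let $\cE$ be of simple type, with coefficients in $L$, and let $\fg$,
$U$ and $V_a$ be as in~\ref{prel-isoc} and~\ref{prel-slopes}. From now
on, $K$ is a separable closure of $k(X)$ and $\Gamma=\Gal(K/k(X))$.
Choose a Cohen ring $\cO_0$ of $k(X)$ with a Frobenius lift $\varphi$,
and let $\cO$ be the completion of its maximal unramified extension.
The ring $B=L\otimes\cO$ is a finite product of fields on which
$\varphi$ and $\Gamma$ act.

Evaluating $\fg$ on $\cO$ gives a semisimple Lie algebra $M$ over $B$,
with a connection $\nabla$, a Frobenius $\Phi$ and an action of
$\Gamma$. For an integer $a$, we have $\gr_aM=V_a\otimes_LB$, where
$V_a$ is horizontal and $\Phi=p^a$ on $V_a$.

The Lie algebra $\gr\fg$ has non-degenerate Killing form, so its
grading is given by a unique section $h_0$ of $\gr_0\fg$. This section
is horizontal and fixed by Frobenius. Lift it to a $\Gamma$-invariant
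element $h\in S_0M$. The operator $\ad h$ acts by distinct scalars on
the graded pieces. Its eigenspaces $M_a$ thus split the slope
filtration and identify $M$ with $\gr M$ as a Lie algebra. Put
\[
N=\bigoplus_{a<0}M_a,\qquad N'=N\oplus Bh.
\]
Both come from subobjects of $\fg$ on $U$, and $\Phi h=h+z$ with
$z\in N$.

Let $\nabla^0$ be the connection on $M$ transported from $\gr M$. The
difference $\nabla-\nabla^0$ takes values in derivations which lower
the filtration. Hence
\begin{equation}\label{eq-mc}
\nabla=\nabla^0+\ad\omega,\qquad\omega=\sum_{a>0}\omega_a,\qquad
\nabla^0\omega+\tfrac12[\omega,\omega]=0,
\end{equation}
where $\omega_a$ is a $1$-form with values in $M_{-a}$. Note that
$\nabla h=\sum a\,\omega_a$.

\subsection{Construction of the classes.}\label{kappa}
Let $E\subset V_{-1}^\vee$ be the space of the linear forms which
vanish on $[\gr_{-a},\gr_{a-1}]$ for all $0<a<1$. Extend
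$\lambda\in E$ to $N$, by zero on the $M_a$ with $a\neq-1$. It then
vanishes on $[N,N]$ and is horizontal by~(\ref{eq-mc}). If $x\in M_a$
with $a<0$, then $\Phi x$ is an eigenvector of $\ad(h+z)$ with
eigenvalue $a$, so it lies in $M_a+[N,N]$. It follows that
$\lambda(\Phi x)=p^{-1}\varphi(\lambda x)$ for all $x\in N$.

The form $\eta_\lambda=\lambda(\nabla h)=\lambda(\omega_1)$ is closed.
Applying $\lambda\circ\nabla$ to $\Phi h=h+z$ gives
\begin{equation}\label{eq-frob}
p^{-1}\varphi\eta_\lambda=\eta_\lambda+d\lambda(z).
\end{equation}
Lemma~\ref{lem-dwork} now provides an $L$-linear and
$\Gamma$-equivariant map
\[
\kappa\colon E\longrightarrow L\otimes\cK(K)
\]
such that $c(\kappa(\lambda))$ is the class of $\eta_\lambda$.

\begin{prop}\label{prop-inj}
The map $\kappa$ is injective.
\end{prop}
\begin{proof}
Let $E_0$ be its kernel. For $\lambda\in E_0$, we have
$\eta_\lambda=dg$ with $g\in B$, by lemma~\ref{lem-dwork}. According
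to~(\ref{eq-frob}), the element $p^{-1}\varphi g-g-\lambda(z)$ is
constant, so it lies in $L\otimes W(k)$. On this ring
$p^{-1}\varphi-1$ is bijective. There is thus a unique choice of $g$
for which the constant vanishes. Putting $\lambda(h)=g$ extends
$\lambda$ to $N'$, compatibly with $\nabla$ and $\Phi$.

By uniqueness, the resulting map $N'\to E_0^\vee\otimes_LB$ is
$\Gamma$-equivariant. Let $\cQ$ be the quotient of $\gr_{-1}\fg$ on
$U_k$ corresponding to $E_0^\vee$. Taking $\Gamma$-invariants and
using~\ref{prel-slopes}(e), we obtain a morphism $N'\to\cQ$ of
convergent $F$-isocrystals on $U_k$ whose restriction to $N$ is
surjective.

By~\ref{prel-slopes}(f), the convergent monodromy group of $\fg$
contains the unipotent group whose Lie algebra is the fibre of $N$.
This group acts trivially on the fibre of $\cQ$, so the morphism
vanishes on $[N,N']=N$. Therefore $\cQ=0$ and $E_0=0$.
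\end{proof}

\begin{dfn}\label{def-heis}
A \emph{Heisenberg form of rank $2b$} for $\cE$ is an $L$-linear form
$\xi$ on $V_{-2}$ such that
\begin{itemize}
\item $\xi$ vanishes on $[\gr_{-a},\gr_{a-2}]$ for all $0<a<1$, and
\item the alternating form $(x,y)\mapsto\xi([x,y])$ on $V_{-1}$ has
rank $2b>0$.
\end{itemize}
No invariance under $\Gamma$ is required. The first condition is empty
if the generic slopes of $\fg$ are integers.
\end{dfn}

\begin{prop}\label{prop-rel}
If $\cE$ has a Heisenberg form of rank $2b$, then there are linearly
independent elements
$\lambda_1,\ldots,\lambda_b,\lambda'_1,\ldots,\lambda'_b$ of $E$ such
that $x_i=\kappa(\lambda_i)$ and $x'_i=\kappa(\lambda'_i)$ satisfy the
hypotheses of~\ref{iso-setup}.
\end{prop}
\begin{proof}
Write the alternating form as $\sum_{i=1}^b\lambda_i\wedge\lambda'_i$.
Each of these linear forms is of the shape $\xi([x,\,\cdot\,])$ with
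$x\in V_{-1}$. For $0<a<1$, the Jacobi identity gives
\[
[\gr_{-1},[\gr_{-a},\gr_{a-1}]]\subset
[\gr_{-1-a},\gr_{a-1}]+[\gr_{-a},\gr_{a-2}],
\]
and $\xi$ vanishes on the right hand side. The $\lambda_i$ and
$\lambda'_i$ thus belong to $E$, and their images under $\kappa$ are
independent by proposition~\ref{prop-inj}. Applying $\xi$ to the
component of degree $-2$ of the last equation in~(\ref{eq-mc}) gives
\[
d\,\xi(\omega_2)+\sum_{i=1}^b\eta_{\lambda_i}\wedge\eta_{\lambda'_i}=0,
\]
which implies~(\ref{eq-iso}).
\end{proof}

\section{$F$-isocrystals coming from small dimension}\label{sec-factor}
\begin{thm}\label{thm-main}
Let $\cE$ be an overconvergent $F$-isocrystal of simple type on a
variety $X$, with coefficients in $L$. If $\cE$ has a Heisenberg form
of rank $2b$, then it comes from dimension $b[L:\Qp]$. If $b=1$, it
comes from dimension $1$.
\end{thm}

The proof uses the following standard facts about fibrations.

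\begin{lemma}\label{lem-fib}
Let $f\colon X'\to Y$ be a smooth surjective morphism of varieties with
geometrically connected fibres, and let $X'_{\bar\eta}$ be its geometric
generic fibre.
\begin{enumerate}
\item The sequence
$\pi_1(X'_{\bar\eta})\to\pi_1(X')\to\pi_1(Y)\to1$ is exact, and so is
its analogue over $k$.
\item Let $\Pi$ be the image of $\pi_1(X'_{\bar\eta})$ in an $\ell$-adic
representation of $\pi_1(X'_k)$. For all $y\in Y(k)$ in a dense open
subset, the image $\Pi_y$ of $\pi_1(X'_y)$ equals $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement is \cite[Lemma~2]{KL}. It shows that $\Pi$ is
normal in the image $\Pi'$ of $\pi_1(X'_k)$ and that $\Pi_y\subset\Pi$.
The Frattini subgroup of the compact $\ell$-adic Lie group $\Pi$ is
open \cite[\S10.6]{Se}. Choose an open normal subgroup $\Delta$ of
$\Pi'$ such that $\Delta\cap\Pi$ is contained in it, and consider the
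corresponding finite \'etale cover of $X'_k$. The number of connected
components of its geometric fibres is constant over a dense open
subset of $Y_k$. On this subset $\Pi_y\Delta=\Pi\Delta$, and hence
$\Pi_y=\Pi$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
Let $\cL$ be a companion of a constant twist of $\cE$ with determinant
of finite order. Replacing $X$ by a finite \'etale cover, we can assume
that the image of $\pi_1(X_k)$ in the representation $\cL$ is torsion
free. This changes neither $K$ nor the Heisenberg form.

Propositions~\ref{prop-rel} and~\ref{prop-cdf} give $K'$, $C$ and
$t=(t_1,\ldots,t_e)$, with $e$ at most the announced dimension, and a
non-zero $\lambda\in E$ such that $\kappa(\lambda)$ comes from
$L\otimes\cK(C)$. Choose a finite extension $F'$ of $k(X)$ in $K'$
which contains $t$ and over which $K'$ is separable. The $dt_i$ are
independent, so $F'$ is a regular extension of the algebraic closure of
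$k(t)$ in $F'$. Spreading out these two fields, we obtain a dominant
and generically finite morphism of varieties $X'\to U$ and a morphism
$f\colon X'\to Y$ as in lemma~\ref{lem-fib}, with $\dim Y=e$.

An automorphism of $\bar K$ which fixes $F'$ and the algebraic closure
of $k(t)$ fixes $C$, so it fixes $\kappa(\lambda)$. As $\kappa$ is
injective and equivariant, it fixes $\lambda$. This means that
$\pi_1(X'_{\bar\eta})$ has non-zero invariants in $V_{-1}^\vee$. By the
first part of the lemma, they form a representation of $\pi_1(Y_k)$.
Consequently, for every $y\in Y(k)$, the restriction of $\gr_{-1}\fg$ to
$X'_y$ has a non-zero quotient which is trivial as an isocrystal.

Let $\Pi$ be the image of $\pi_1(X'_{\bar\eta})$ in the representation
$\cL$, and suppose that it is infinite. It is a normal subgroup of the
image of $\pi_1(X'_k)$, whose Zariski closure has almost simple neutral
component by~\ref{prel-isoc}(a). The Zariski closure of $\Pi$
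therefore has the same dimension as $G$. Choose $y$ with $\Pi_y=\Pi$.
Applying~\ref{prel-isoc}(a) to $X'_y$, which is defined over a finite
field, we find that the geometric monodromy group of $\cE_{|X'_y}$
contains $G^0$. By~\ref{prel-slopes}(f), the convergent monodromy group
of $\fg_{|X'_y}$ then contains the parabolic subgroup with Lie algebra
$S_0$. This Lie algebra contains a lift of $h_0$, which acts on
$\gr_{-1}$ as $-1$. So $\gr_{-1}\fg$ has no non-zero trivial quotient
on $X'_y$, contrary to what we have just seen.

The group $\Pi$ is thus finite and, being torsion free, trivial. By the
lemma, $\cL_{|X'}$ is a pull-back from $Y$. After an \'etale base change
on $Y$, the morphism $f$ has a section $s$, and
$\cL_{|X'}\cong f^*s^*\cL_{|X'}$. The $F$-isocrystals $\cE_{|X'}$ and
$f^*s^*\cE_{|X'}$ then have the same characteristic polynomials. The
first one is absolutely irreducible, since its monodromy group still
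contains $G^0$. They are isomorphic by~\ref{prel-isoc}(c).
\end{proof}

\begin{cor}\label{cor-curve}
Let $\cE$ be of simple type, and assume that its gaps at two adjacent
nodes of the Dynkin diagram are equal to $1$. Then $\cE$ comes from
dimension $1$. If its determinant has finite order, all its
$\ell$-adic companions are of geometric origin.
\end{cor}
\begin{proof}
Let $\alpha$ and $\beta$ be the two simple roots. The root
$\alpha+\beta$ has no other decomposition as a sum of two positive
roots. Over an algebraically closed field, the projection of
$\gr_{-2}$ onto the root space of $-\alpha-\beta$ therefore satisfies
the conditions of definition~\ref{def-heis} with $b=1$. These
conditions define a locally closed $L$-subscheme of $V_{-2}^\vee$. It
is non-empty, so it has a point over a finite extension $L'$ of $L$.
Theorem~\ref{thm-main} applies over $L'$. Its proof gives an
isomorphism between two objects defined over $L$, and these are then
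isomorphic over $L$.

Let $\cL$ be a companion. The sheaves $\cL_{|X'}$ and
$f^*s^*\cL_{|X'}$ have the same characteristic polynomials. The
irreducible constituents of $s^*\cL_{|X'}$ are, up to constant twists,
of geometric origin on the curve $Y$ by~\cite{LL}. So the irreducible
constituents of $\cL_{|X'}$ are of geometric origin. Over an open
subset where $X'\to X$ is finite, $\cL$ is a subquotient of the direct
image of one of them.
\end{proof}

\begin{cor}\label{cor-extremal}
Let $\cE$ be absolutely irreducible of rank $n\geq3$, with determinant
of finite order. Assume that two of its slopes at some closed point
differ by $n-1$. Then either $G^0$ is the image of $\SL_2$ in its
irreducible representation of dimension $n$, or $\cE$ comes from
dimension $1$ and its companions are of geometric origin.
\end{cor}
\begin{proof}
The Newton polygon goes up under specialization, so the extreme generic
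slopes differ by at least $n-1$. By~\ref{prel-slopes}(d), the generic
slopes are $\frac{1-n}2,\frac{3-n}2,\ldots,\frac{n-1}2$. They are the
eigenvalues of the grading element $h_0$ in the Lie algebra of the
semisimple group $G^0$. As they are distinct and have integral
differences, all gaps are positive integers, hence equal to $1$.

It follows that $2h_0$ is the semisimple element of a principal
$\mathfrak{sl}_2$-triple. In view of its eigenvalues, this
$\mathfrak{sl}_2$ acts irreducibly. A tensor product of two non-trivial
representations of $\mathfrak{sl}_2$ is reducible, so $G^0$ is almost
simple and $\cE$ is of simple type. Corollary~\ref{cor-curve} applies
unless $G^0$ has rank one.
\end{proof}

\begin{cor}\label{cor-ordinary}
Let $\cE$ be of simple type and of rank $n$, with coefficients in
$\Qp$. Assume that its generic slopes are integers, and let $m_s$ be
the multiplicity of the slope $s$.
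\begin{enumerate}
\item Either all generic slopes of $\fg$ belong to $\{-1,0,1\}$, or
$\cE$ comes from dimension $n-2$.
\item If $G^0=\SL_n$, then $\cE$ comes from dimension $m_s$ for every
generic slope $s$ other than the smallest and the largest.
\end{enumerate}
\end{cor}
\begin{proof}
Let $W_s$ be the $\Qp$-vector space of dimension $m_s$ attached to
$\gr_s\cE$. The graded Lie algebra $\bigoplus V_a$ acts faithfully on
$\bigoplus W_s$. For $w\in W_{s+1}$ and $w'\in W_{s-1}^\vee$, define
$\xi(x)=w'(xw)$ on $V_{-2}$. The form
\[
\xi([x,y])=w'(xyw)-w'(yxw)
\]
on $V_{-1}$ factors through the map
$x\mapsto(xw,w'\circ x)\in W_s\oplus W_s^\vee$, so its rank is at most
$2m_s$. If it is non-zero, theorem~\ref{thm-main} shows that $\cE$
comes from dimension $m_s$, and $m_s\leq n-2$.

By~\ref{prel-slopes}(d), all gaps are $0$ or $1$, so $V_{-1}$ generates
$\bigoplus_{a<0}V_a$. If $\fg$ has a slope outside $\{-1,0,1\}$, then
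$[V_{-1},V_{-1}]\neq0$ and the form is non-zero for some $s$, $w$ and
$w'$. If $G^0=\SL_n$, the slopes are consecutive integers and the form
is non-zero for each intermediate $s$ and all non-zero $w$ and $w'$.
\end{proof}

\subsection{Remarks.}
\subsubsection{}
A single gap equal to $1$ does not bound the dimension. Take a Hilbert
modular variety in characteristic $p$, with $p$ split in the totally
real field. The universal abelian scheme gives $F$-isocrystals of rank
$2$ with coefficients in $\Qp$ and generic slopes $0$ and $1$. If one
of them came from a smaller dimension, the abelian scheme would have
finite geometric $\ell$-adic monodromy on a curve in the ordinary
locus. It would then be isotrivial on that curve, which is impossible.

\subsubsection{}
Lemma~\ref{lem-rank-one} removes the factor $[L:\Qp]$ from
theorem~\ref{thm-main} when $b=1$. We do not know if it can be removed
for larger $b$.

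\end{document}
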